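# When is the percolation threshold of a transitive graph asymptotic to 1/degree?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterise the sequences of infinite transitive graphs of superlinear growth and degree $d\to\infty$ for which $p_c\sim1/d$. The only obstruction is a partition into blocks of size $O(d)$ in which each vertex has $O(1)$ neighbours outside its block. In particular, spread-out percolation has the mean-field threshold on every transitive graph of superlinear growth. This extends the theorem of Spanos and Tointon for polynomial growth and answers a question of Georgakopoulos.

## 1. Introduction

Graphs are simple, connected and locally finite, and percolation is Bernoulli bond percolation. We write $N(u)$ for the neighbourhood of $u$, $\partial A$ for the edge boundary of $A$, $B_r$ for a ball of radius $r$, and $K_o$ for the cluster of $o$. The graph $G^r$ joins distinct vertices at distance at most $r$ in $G$. Let $\zeta(\lambda)$ be the survival probability of a Poisson$(\lambda)$ branching process.

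### Previous results

Every infinite $d$-regular graph has $p_c\ge1/(d-1)$. We ask when this bound is asymptotically sharp.

- Sharpness holds for high-dimensional lattices (Kesten [K]), and when the Cheeger constant is $(1-o(1))d$ (Benjamini and Schramm [BS]).
- Penrose [P] proved $p_c(G^r)\sim1/|B_r|$ for Euclidean lattices. Spanos and Tointon [ST] extended this to transitive graphs of superlinear *polynomial* growth, using their nilpotent structure.
- Georgakopoulos [G] calls a Cayley graph *percolative* if $p_c(G^r)\sim1/|B_r|$. He asked whether all groups are percolative, and suspected that the groups of Wilson and of Kassabov and Pak are not.
- For general transitive graphs of superlinear growth, the best upper bound is $p_c\le C/d$, with $C$ universal. It was conjectured by Easo and Hutchcroft [EH] and proved in 2026 by Hartarsky, Severo and Teixeira [HST]. Examples in [EH] have $d\to\infty$ and $p_c>3/d$.

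### New results

For a $d$-regular graph $G=(V,E)$ put
$$\Phi(t)=\min\{|\partial A|: A\text{ finite},\ |A|\ge t,\ |V\setminus A|\ge t\},\qquad \kappa(G)=\Phi(\sqrt d)/d,$$
where $\min\emptyset=\infty$.

**Theorem 1.** Let $G_n$ be infinite transitive graphs of superlinear growth, with degrees $d_n\to\infty$. The following are equivalent.

- (a) $d_n\,p_c(G_n)\to1$.
- (b) For every $\lambda>1$, $\mathbb P_{\lambda/d_n}(|K_o|=\infty)\to\zeta(\lambda)$.
- (c) $\kappa(G_n)\to\infty$.
- (d) There is no $M$ such that infinitely many $G_n$ have an automorphism-invariant partition into blocks of size at most $Md_n$ in which each vertex has at most $M$ neighbours outside its block.

The growth assumption is needed, since linear growth gives $p_c=1$.

**Corollary 2.**

1. Every transitive graph $G$ of superlinear growth satisfies $p_c(G^r)=(1+o(1))/|B_r|$. The error tends to $0$ as $|B_r|\to\infty$, uniformly over all such $G$ and all $r\ge2$. In particular, every Cayley graph of a finitely generated group that is not virtually cyclic is percolative.
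2. Cayley graphs of such groups, with degrees $d_n\to\infty$, fail to satisfy $p_c\sim1/d_n$ exactly when, along a subsequence, all but $O(1)$ generators lie in a subgroup of order $O(d_n)$. For torsion-free groups, $p_c\sim1/d_n$ therefore holds for arbitrary generating sets.

Section 5 deduces, for groups that are not virtually cyclic, Georgakopoulos's conjecture that his percolation dimensions are quasi-isometry invariants.

The main step needs no symmetry. Define
$$\delta(G)=d\sum_{k\ge0}\frac{\log\big(d\,\Phi(2^k\sqrt d)\big)}{\Phi(2^k\sqrt d)},$$
where terms with $\Phi=\infty$ are zero.

**Theorem 3.** For every $\lambda>1$ there are $c,\delta_0,d_0>0$ with the following property. Let $G$ be $d$-regular with $d\ge d_0$ and $\delta(G)\le\delta_0$, and let $p=\lambda/d$. Then for all vertices $o,b$ and all $n\ge1$:

- (i) if $G$ is infinite, $\mathbb P(n\le|K_o|<\infty)\le e^{-c\min(n,\kappa(G))}$;
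- (ii) if $G$ is finite, $\mathbb P(|K_o|\ge n,\ |K_o\cap N(b)|<cd)\le2e^{-c\min(n,\kappa(G))}$.

### Method and credit

Our proof shares a broad outline, local branching followed by coarse-graining, with the argument that Broutin, Devroye and Lugosi [BDL] use for geometric irrigation graphs. There, an exploration with mean offspring above $1$ remains a supercritical branching random walk while the used vertices form a small fraction of each neighbourhood. They round this walk to a grid of boxes. They then finish with a coarse percolation estimate, in which constants no longer matter.

A general graph has no grid. We use random cells instead, chosen so that rounding a vertex to the centre of its cell is exactly one step of simple random walk. Rounding then loses nothing in expectation, which preserves the constant $1$.

Random cutsets were used in Peierls estimates by Easo, Severo and Tassion [EST]. We generate ours by Karger's contraction algorithm with the smallest-part rule. That rule comes from the 2026 solution of the Benjamini–Schramm isoperimetric question, described in [HST, §1.3]. We also use Robbins's method of mixing supermartingales and the atom method of Mader and Watkins.

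## 2. Quoted results

**(T1)** [HST, Lemma 4.1], based on work of Tessera and Tointon. There is a universal $c_0>0$ such that every finite set $A$ in a transitive graph of superlinear growth and degree $d$ has $|\partial A|\ge c_0\sqrt{d|A|}$.

**(T2)** [HST, Theorem 1.1]. In an infinite weighted graph, open each edge $e$ independently with probability $1-e^{-w_e}$. Let $\phi(n)$ be the infimum of the boundary weights of finite sets with at least $n$ vertices. If $\Sigma=\sum_{k\ge0}1/\phi(2^k)<1/625$, then each vertex is in an infinite cluster with probability at least $1-\exp(-(1-25\sqrt\Sigma)\phi(1))$.

**(T3)** [DT]. Let $G$ be infinite and transitive, and let $A\ni o$ be finite. If
$$p\sum_{xy\in\partial A,\ x\in A}\mathbb P_p(o\leftrightarrow x\text{ in }A)<1,$$
then $p\le p_c$.

**(T4)** Consider $d$-regular graphs with $d\to\infty$ and $p=\lambda/d$, where $\lambda>1$. For fixed $n$, $\mathbb P(|K_o|\ge n)$ converges to a number $\zeta_n(\lambda)$, and $\zeta_n(\lambda)\downarrow\zeta(\lambda)$. Also $\mathbb P(|K_o|\ge\sqrt d)\to\zeta(\lambda)$. Finally, some cluster has at least $\sqrt d$ vertices with probability at least $1-e^{-c\sqrt d}$.

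Statement (T4) is the standard branching comparison. Until $\varepsilon d$ vertices have been found, the exploration lies between branching processes with offspring laws $\mathrm{Bin}(\lfloor(1-\varepsilon)d\rfloor,p)$ and $\mathrm{Bin}(d,p)$. For the last assertion, restart whenever a cluster dies before reaching size $\sqrt d$. There is room for $c\sqrt d$ attempts, each with conditional success probability at least $c$.

Below, $d$ is large. The positive constants $c,C$ depend only on $\lambda$ (and on $\lambda_1$ in Section 4), and may change from line to line.

## 3. Proof of Theorem 3

Choose $s>0$ with $\mu:=\lambda(1-e^{-s})>s$. Then choose $\eta\in(0,1/2)$ with
$$\gamma:=\mu(1-2\eta)-s-2\eta>0 .$$
Write $K=K_o$, $\kappa=\kappa(G)$ and $\delta=\delta(G)$. When $K$ is finite, put
$$f(u)=|K\cap N(u)|/d,\qquad h=\min(f,\eta),\qquad D=\{u:f(u)<\eta\}.$$
Call $u\in D$ *thick* if it has at least $\eta d$ neighbours in $D$, and *thin* otherwise.

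### 3.1 Betting on the exploration

Initially only $o$ is discovered. At each step, query the first unqueried edge, in a fixed order, from a discovered vertex to an undiscovered vertex $u$. Call $u$ the *target*. It becomes discovered if the edge is open.

If $K$ is finite, each $u\notin K$ is a target exactly $df(u)$ times. Hence every $u$ is a target at least $d\,(h(u)-\eta\mathbf 1_K(u))$ times.

A gambler starts with capital $1$ and decides before each query whether to bet. A bet multiplies her capital by $\exp(\mu/d-s\mathbf 1\{\text{the edge is open}\})$. This factor has mean $e^{\mu/d}(1-\mu/d)\le1$. Her capital is therefore a nonnegative supermartingale under any strategy, including a randomised one.

As a first application, let $G$ be finite, and bet exactly when the target is in $N(b)$. If $b$ turns out to be thin, the logarithm of the final capital is at least
$$\mu\sum_{u\in N(b)}h(u)-(\mu\eta+s)|K\cap N(b)|\ \ge\ \mu(1-\eta)\eta d-(\mu\eta+s)\eta d\ \ge\ \gamma\eta d .$$
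Markov's inequality gives
$$\mathbb P(b\in D\text{ and }b\text{ is thin})\le e^{-\gamma\eta d}.\tag{1}$$

### 3.2 The sparse region

Let $D^*$ be the graph on $D$ whose edges are the edges of $G[D]$ with at least one thick endpoint. We define an event $\mathcal E$ and, on that event, a set $S$ determined by $K$.

- If $G$ is infinite, fix a finite set $\Lambda\ni o$ and let $\mathcal E=\{K\subset\Lambda\}$. Let $S$ be the union of the infinite components of $D^*$. All vertices at distance at least $3$ from $K$ are thick, so $V\setminus S$ is finite.
- If $G$ is finite, let $\mathcal E=\{b\in D\text{ and }b\text{ is thick}\}$. Let $S$ be the component of $b$ in $D^*$.

Put
$$m=\frac1d\sum_{u\in S}\sum_{v\in N(u)}h(v).$$

**Lemma 4.** On $\mathcal E$ we have $|\partial S|\le2dm/\eta$ and $\sum_{S}f\le m/(1-\eta)$. If also $|K|\ge n$, then $m\ge c\min(n,\kappa)$.

*Proof.* Let $e_1$ count the edges from $S$ to $V\setminus D$, and let $e_2$ count the other edges of $\partial S$. Then $m\ge\eta e_1/d$. Edges of the second kind have two thin endpoints, so $e_2\le\eta e_1/(1-\eta)$. This gives the first bound.

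For the second, use $f=h$ on $S$ and $h=\eta$ off $D$:
$$\sum_Sf-m=\frac1d\sum_{uv\in\partial S,\ u\in S}(h(u)-h(v))\le\frac{\eta e_2}d\le\frac{\eta m}{1-\eta}.$$

Finally, $|K|=\sum_Vf\le2m+|V\setminus S|$. So either $m\ge n/4$ or $|V\setminus S|\ge n/2$. Suppose the latter, and note that $|S|\ge\eta d\ge\sqrt d$. If $|V\setminus S|\ge\sqrt d$, then $|\partial S|\ge\kappa d$. Otherwise $|\partial S|\ge(n/2)(d-\sqrt d)$. In both cases the first bound finishes the proof. ∎

We will show that
$$\mathbb E\big[e^{\gamma m/2}\,\mathbf 1_{\mathcal E}\big]\le1 .\tag{2}$$
By Lemma 4 and Markov's inequality, (2) gives (i) on letting $\Lambda\uparrow V$. Together with (1) and $\kappa\le\lceil\sqrt d\rceil$, it also gives (ii).

To prove (2), we let the gambler guess a rounded version of $S$ and bet on it.

### 3.3 Random cells

The randomness in this subsection is independent of the percolation. We write $\mathbf E$ for expectation over it, with the percolation configuration fixed in $\mathcal E$.

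Let $Z$ contain each vertex independently with probability $(\log^2d)/d$. Given $Z$, each vertex $u$ independently picks $z(u)$ uniformly from $N(u)\cap Z$, or from $N(u)$ if that set is empty. By symmetry,
$$z(u)\text{ is uniformly distributed on }N(u).\tag{3}$$
The *cells* are the nonempty fibres of $z$. Each has at most $d$ vertices and diameter at most $2$ in $G$.

Call $u$ *bad* if $N(u)\cap Z=\emptyset$, or if $|z^{-1}(y)|<\sqrt d$ for some $y\in N(u)\cap Z$. Every vertex in a cell of size less than $\sqrt d$ is bad.

By Chernoff's bound, outside an event of probability $e^{-c\log^2d}$, all $v$ within distance $2$ of $u$ satisfy $1\le|N(v)\cap Z|\le2\log^2d$. Given such a $Z$, each $|z^{-1}(y)|$ with $y\in N(u)\cap Z$ dominates $\mathrm{Bin}(d,1/(2\log^2d))$. So $u$ is bad with probability at most $e^{-c\log^2d}$.

Let $U_0=z^{-1}(S)$. Call a thick vertex $v\in S$ *missed* if no vertex of $U_0$ is within distance $2$ of it. If $v$ is missed, then either $v$ is bad or $Z$ avoids $N(v)\cap S$, a set of at least $\eta d$ vertices. We can therefore fix
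$$\xi=e^{-c\log^2d}$$
so that each vertex is bad or missed with probability at most $\xi$.

A missed vertex $v$ has $z(v)\notin S$, so it is an endpoint of an edge of $\partial S$. The expected number of missed vertices is thus at most $\xi|\partial S|$. Let $U$ be the union of $U_0$ and the cells of the missed vertices.

**Lemma 5.** We have
$$\mathbf E\sum_{U}h\ge m,\qquad \mathbf E|K\cap U|\le\frac m{1-\eta}+d\xi|\partial S|,\qquad \mathbf E|\partial U|\le4|\partial S| .$$

*Proof.* By (3), $\mathbf E\sum_{U_0}h=m$ and $\mathbf E|K\cap U_0|=\sum_Sf$. If $uv\in\partial U_0$, then one of the edges $z(u)u$, $uv$, $vz(v)$ lies in $\partial S$. Summing over $uv$ and using (3) gives $\mathbf E|\partial U_0|\le3|\partial S|$. Each missed vertex adds at most $d$ vertices and $d^2$ boundary edges. Now apply Lemma 4. ∎

A *chain* is a sequence of vertices with consecutive distances at most $7$. The *islands* are the chain-connected components of $V\setminus U$. They are finite unions of cells, and their boundaries partition $\partial U$.

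### 3.4 Guessing an island

Give a pair of vertices weight $1$ if they are adjacent, weight $d^{-7}$ if their distance lies in $[2,7]$, and weight $0$ otherwise. For finite $A$, let $w(A)$ be the total weight of the pairs with exactly one end in $A$. An edge lies on at most $28d^6$ paths of length at most $7$, so
$$|\partial A|\le w(A)\le2|\partial A| .$$

For each vertex $x$ we define a law $\pi_x$ on finite sets. It depends on the cells but not on the percolation. First choose a *sink* $\Omega$.

- If $G$ is infinite, fix a finite set $\Lambda'$ containing the neighbours of $V\setminus S$ for each of the finitely many possible $K\subset\Lambda$. Let $\Omega$ be the union of the cells not contained in $\Lambda'$. Then $\Omega$ is cofinite. On $\mathcal E$ we have $V\setminus U\subset\Lambda'$, and so $\Omega\subset U$.
- If $G$ is finite, let $\Omega$ be the cell of a uniformly random vertex within distance $2$ of $b$. On $\mathcal E$, the vertex $b$ is within distance $2$ of $U$. So $\Omega\subset U$ with probability at least $1/(d^2+1)$.

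If $x\in\Omega$, output $\emptyset$. Otherwise start from the partition of $V$ into $\Omega$ and the remaining cells. Call a part *active* if it contains neither $x$ nor $\Omega$.

While active parts exist, select a smallest one, $A$. Pick a pair $u\in A$, $v\notin A$ with probability proportional to its weight, and merge $A$ with the part of $v$. When no active part remains, output the part containing $x$. Let $\pi_x$ be the law of the output.

For an island $I$, let $\beta(I)$ count the pairs $u\in I$, $v\notin I$ at distance at most $7$ for which $u$ or $v$ is bad. Define
$$\operatorname{cost}(I)=s+\log(1/\eta)+\max_{x\in I}\log\big(1/\pi_x(I)\big).$$

**Lemma 6.** Every island satisfies $\operatorname{cost}(I)\le C\delta|\partial I|/d+C\beta(I)\log^2d$.

*Proof.* Fix $x\in I$ and a sink $\Omega\subset U$.

*Connectivity.* We claim that every vertex of $V\setminus I$ is joined to $\Omega$ by a chain in $V\setminus I$. Each vertex of $S$ is thick or adjacent to a thick vertex of $S$, so it is within distance $3$ of $U$. Each vertex of $U$ is within distance $2$ of $S$.

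Given $y\in U$, take a path in $S$ that starts within distance $2$ of $y$ and goes to infinity, or to $b$ if $G$ is finite. Replacing each of its vertices by a nearest vertex of $U$ gives a chain in $U$ from $y$ to $\Omega$. Every other island is chain-connected and adjacent to $U$. This proves the claim.

*One step.* Say that a pair *crosses* if it has exactly one end in $I$. If no crossing pair is ever picked, the output is $I$.

Suppose none has been picked so far. The selected part $A$ then lies in $I$ or in $V\setminus I$. Let $w_I(A)$ be the weight of the crossing pairs with an end in $A$. The step picks a crossing pair with probability $q=w_I(A)/w(A)$.

Since $A$ contains neither $x$ nor $\Omega$, connectivity provides a non-crossing pair of positive weight leaving $A$. Hence $1-q\ge d^{-7}/w(A)$. Put $g(y)=\log(d^7y)/y$, which decreases on $[1,\infty)$. Treating $q\le1/2$ and $q>1/2$ separately, we obtain both
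$$-\log(1-q)\le2q\log(d^7w(A))\le2w_I(A)\,g(|\partial A|)\tag{4}$$
and
$$-\log(1-q)\le\log(2d^7w(I)).\tag{5}$$

*Summing the steps.* We use (5) for the last step and (4) for the others. At any earlier step there is a second active part, at least as large as $A$. Therefore $|\partial A|\ge\Phi(|A|)$.

The successive selected parts containing a given vertex $u$ at least double in size. They all have size at least $\sqrt d$ unless $u$ is bad. Summing over the steps before the last,
$$\sum_{A\ni u}g(|\partial A|)\le\sum_{k\ge0}g(\Phi(2^k\sqrt d))+\mathbf 1_{\{u\text{ bad}\}}\,g(1)\log_2d\le\frac{7\delta}d+C\,\mathbf 1_{\{u\text{ bad}\}}\log^2d .$$
Multiply by the pair weights and sum over both ends of each crossing pair. The bounds (4) then total at most $C\delta|\partial I|/d+C\beta(I)\log^2d$.

This holds along every non-crossing history. The probability of never crossing is an average of $\prod(1-q)$ over such histories, so the same total bounds their contribution to $\operatorname{cost}(I)$.

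*Remaining terms.* The last step, the choice of sink and $s+\log(1/\eta)$ contribute at most $C\log(d|\partial I|)$. If $I$ and $V\setminus I$ both have at least $\sqrt d$ vertices, the term $k=0$ of $\delta$ gives $\log(d|\partial I|)\le\delta|\partial I|/d$. Otherwise one side consists of bad vertices, so $\beta(I)\ge1$, and also $|\partial I|\le d^{3/2}$. The stated bound follows in both cases. ∎

Every vertex of $U$ is within distance $2$ of $S$, and every vertex outside $U$ is adjacent to $V\setminus S$. So each pair counted by some $\beta(I)$ lies within bounded distance of $\partial S$. There are at most $d^C|\partial S|$ such pairs. Lemmas 5 and 6 therefore give
$$\mathbf E\sum_I\operatorname{cost}(I)\le(C\delta+d^C\xi)\,|\partial S|/d.\tag{6}$$

### 3.5 The strategy

The gambler knows the cells. She keeps a forbidden set $R$, initially empty, and bets exactly when the target lies outside $R$. Whenever a vertex $x\notin R$ is discovered, including $x=o$, she tosses a coin with success probability $\eta$. On success she adds to $R$ an independent sample from $\pi_x$.

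On $\mathcal E$, let $X$ be her final capital averaged over her coins and samples. The number of queries is bounded on $\mathcal E$, so the supermartingale property gives
$$\mathbb E[\mathbf 1_{\mathcal E}\,\mathbf EX]\le1.$$

The exploration does not depend on her actions. We bound $X$ from below by keeping a single outcome of her randomisation. In this outcome, when the first vertex of an island $I$ is discovered, her coin succeeds and she adds exactly $I$. All her other coins fail. This outcome has probability at least
$$(1-\eta)^{|K\cap U|}\prod_I\Big(\eta\min_{x\in I}\pi_x(I)\Big).$$

Here $R$ never meets $U$, so she bets on every query with target in $U$. The number of open edges she bets on is at most $|K\cap U|$ plus the number of islands. Using the count of targets in §3.1 and $\log(1-\eta)\ge-2\eta$, we get
$$\log X\ \ge\ \mu\sum_Uh-(\mu\eta+s+2\eta)|K\cap U|-\sum_I\operatorname{cost}(I).$$
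Since $\mu-(\mu\eta+s+2\eta)/(1-\eta)=\gamma/(1-\eta)$, Lemma 5 and (6) yield
$$\mathbf E\log X\ge\gamma m-(C\delta+d^C\xi)\,|\partial S|/d .$$
By Lemma 4, $|\partial S|/d\le2m/\eta$. So the right side is at least $\gamma m/2$ if $\delta_0$ is small and $d_0$ is large. Jensen's inequality gives $\mathbf EX\ge e^{\gamma m/2}$. This proves (2), and hence Theorem 3. ∎

## 4. Proof of Theorem 1

We drop the index of the sequence. The implication (b)⇒(a) follows from $p_c\ge1/d$.

### 4.1 (a) implies (c)

Suppose $\kappa\le M$ along a subsequence. Take a finite $A$ with $|A|\ge\sqrt d$ and $|\partial A|\le Md$. Choose $\lambda>1$, and then $n$, so that $\lambda M\zeta_n(\lambda)<1$.

At $p=\lambda/d$, the average over $o\in A$ of the left side in (T3) is at most
$$p\,|\partial A|\,\big(n/|A|+\mathbb P(|K_o|\ge n)\big)\le\lambda M\zeta_n(\lambda)+o(1)<1 .$$
Hence $p_c\ge\lambda/d$ eventually along the subsequence, and (a) fails.

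### 4.2 Blocks, and the equivalence of (c) and (d)

**Lemma 7.** Let $G$ be infinite and transitive, and let $L\ge0$ be an integer. Let $F_*$ be the minimum of $F(A)=|\partial A|+L|A|$ over finite sets with $|A|\ge\sqrt d$. Suppose $F_*<d^{3/2}/2$. Then the minimisers of least size form an invariant partition of $V$ into blocks of size greater than $d/2$. Every vertex has the same number $j\ge1$ of neighbours outside its block.

*Proof.* A set with $\sqrt d\le|A|\le d/2$ has $|\partial A|\ge d^{3/2}/2$. So minimisers have size greater than $d/2$.

Suppose that $A\ne B$ are intersecting minimisers of least size. Counting edges gives
$$F(A\cap B)+F(A\cup B)\le2F_*,\qquad F(A\setminus B)+F(B\setminus A)\le2F_* .$$
If $|A\cap B|\ge\sqrt d$, the first inequality makes $A\cap B$ a smaller minimiser. Otherwise both differences have at least $\sqrt d$ vertices, and the second makes $A\setminus B$ a smaller minimiser. So these minimisers are disjoint.

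Automorphisms permute them. By transitivity they cover $V$, and $j$ is constant. Finally $j\ge1$, because $G$ is infinite and connected. ∎

Suppose $\kappa<\sqrt d/2$ and take $L=0$. The blocks satisfy $j|A|=\kappa d$, so
$$|A|\le\kappa d,\qquad j\le2\kappa.\tag{7}$$
This proves (d)⇒(c). Conversely, a block as in (d) has more than $d-M$ vertices and at most $M^2d$ boundary edges. It forces $\kappa\le M^2$, so (c)⇒(d).

### 4.3 (c) implies (b)

The upper bound in (b) follows from (T4). For the lower bound, split the sequence into two cases.

**Case 1: $\kappa\ge\log^3d$.** Each term of $\delta(G)$ with $k\le3\log_2d$ contributes $O(1/\log^2d)$. By (T1), each later term contributes $O(dk2^{-k/2})$. Hence $\delta(G)\to0$. Theorem 3(i) and (T4) give
$$\mathbb P(|K_o|=\infty)\ge\zeta_n(\lambda)-e^{-cn}-o(1)$$
for each fixed $n$. Now let $n\to\infty$.

**Case 2: $\kappa<\log^3d$ and $\kappa\to\infty$.** We apply Theorem 3 inside blocks and then collapse the blocks.

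*Choice of blocks.* Take $L=\lceil\log^3d\rceil$. By (7), $F_*\le(L+1)\kappa d\le d\log^7d$, so Lemma 7 applies. Put $W=F_*/d$. Each block $A$ satisfies
$$\tfrac12\log^3d\le W\le\log^7d,\qquad|A|\le Wd,\qquad|\partial A|\le Wd,\qquad j\le2W .$$

The graph $H=G[A]$ is regular of degree $d'=d-j\sim d$. Split $A$ into sets $A_1,A_2$ of size at least $\sqrt d$, with $e(A_1,A_2)$ edges between them. Then
$$2F_*\le F(A_1)+F(A_2)=F_*+2e(A_1,A_2),$$
so $e(A_1,A_2)\ge Wd/2$. The same bound holds if the smaller side has size in $[\sqrt{d'},\sqrt d)$, since the cut then has at least $\sqrt{d'}(d'-\sqrt d)$ edges.

It follows that $H$ is connected and $\kappa(H)\ge W/2$. Also $\delta(H)\to0$, since it has $O(\log d)$ nonzero terms, each contributing $O(1/\log^2d)$.

*Connections through one block.* Fix $\lambda_1\in(1,\lambda)$. Open the edges inside blocks in two independent rounds, with probabilities $\lambda_1/d'$ and $(\lambda-\lambda_1)/(2d)$. Give each edge between blocks weight $1/d$, where an edge of weight $w$ is open with probability $1-e^{-w}$. This model is dominated by percolation with parameter $\lambda/d$.

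Call a first-round cluster $Q\subset A$ *dense* if every vertex of $A$ has at least $cd'$ neighbours in $Q$, with $c$ from Theorem 3 for $\lambda_1$. Apply Theorem 3(ii) to $H$, with a union bound over $o$ and $b$. Outside an event of probability $2|A|^2e^{-cW/2}$, every first-round cluster of size at least $\sqrt{d'}$ is dense. By (T4), for some $c_1\in(0,1)$:

- each block contains a dense cluster with probability at least $1-e^{-c_1W}$;
- the first-round cluster of $o$ is dense with probability at least $\zeta(\lambda_1)-o(1)$.

Condition on the first round and fix a dense $Q$. In the second round, the vertices of $A\setminus Q$ acquire an edge to $Q$ independently, each with probability at least $c$.

Consider a set of edges of $\partial A$, each of weight at most $1/d$. Let $a$ be its total weight and $a_u\le1$ its weight at $u\in A$. After decreasing $c_1$, the probability that one of these edges is open and is connected to $Q$ inside $A$ is at least
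$$1-\prod_{u\in A}\big(1-c(1-e^{-a_u})\big)\ge1-e^{-c_1a}.\tag{8}$$

*Collapsing the blocks.* Put $\sigma=c_1/5$. To *collapse* a block, identify its vertices and multiply the weights of its boundary edges by $\sigma$.

Take a finite union $\Lambda$ of blocks containing $o$, and identify $V\setminus\Lambda$ to a single vertex $*$. We collapse the blocks of $\Lambda$ one at a time and track $\mathbb P(o\leftrightarrow*)$. When treating a block $A$, we condition on all edges that do not meet $A$, and consider clusters in the graph with $A$ removed.

Begin with the block of $o$. Let $a$ be the weight of the edges from it to the cluster of $*$. By (8), the conditional connection probability before collapsing is at least $(\zeta(\lambda_1)-o(1))(1-e^{-c_1a})$. After collapsing it is $1-e^{-\sigma a}$. So the old probability is at least $\zeta(\lambda_1)-o(1)$ times the new one.

We claim that collapsing any other block $A$ does not increase the connection probability. If $o$ and $*$ are connected outside $A$, nothing changes. Otherwise let $a,a'\le W$ be the weights from $A$ to their two clusters. After collapsing, the connection probability is $(1-e^{-\sigma a})(1-e^{-\sigma a'})$. Before collapsing, (8) and Harris's inequality show that it is at least
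$$(1-e^{-c_1W})(1-e^{-c_1a})(1-e^{-c_1a'}).$$
Put $t=c_1a$. If $t\ge2$, the product of the first two factors is at least $1-2e^{-t}\ge1-e^{-t/5}$. If $t\le2$, it is at least $(1-e^{-t})/2\ge t/5\ge1-e^{-t/5}$. This proves the claim.

Let $\bar G$ be the weighted graph obtained by collapsing every block of $G$. Letting $\Lambda\uparrow V$ gives
$$\mathbb P_{\lambda/d}(|K_o|=\infty)\ge(\zeta(\lambda_1)-o(1))\,\mathbb P_{\bar G}(o\leftrightarrow\infty).$$

In $\bar G$, each edge of $G$ between blocks has weight $\sigma^2/d$. Blocks have more than $d/2$ vertices, so the definition of $\kappa$ and (T1) give
$$\phi(n)\ge\sigma^2\max\big(\kappa,\ c_0\sqrt{n/2}\big).$$
Therefore $\sum_k1/\phi(2^k)\le C(\log\kappa)/\kappa\to0$. By (T2), $\mathbb P_{\bar G}(o\leftrightarrow\infty)\to1$. Letting $\lambda_1\uparrow\lambda$ proves (b), and completes the proof of Theorem 1. ∎

## 5. Consequences

**Proof of Corollary 2.** For part 1, note that $G^r$ is transitive and has superlinear growth. Suppose it has a partition as in (d). Some edge $uv$ of $G$ joins two different blocks. Each vertex within $G$-distance $r-1$ of $u$ is either a $G^r$-neighbour of $u$ outside the block of $u$, or a $G^r$-neighbour of $v$ outside the block of $v$.

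Hence $|B_{r-1}|\le2M$, and $|B_r|\le|B_{r-1}|^2\le4M^2$. So (d) holds along every sequence of pairs $(G,r)$ with $r\ge2$ and $|B_r|\to\infty$. The statement about groups follows because a finitely generated group that is not virtually cyclic has superlinear growth.

For part 2, in an invariant partition of a Cayley graph the block of the identity is a subgroup. So if (d) fails, then along a subsequence a subgroup of order at most $Md$ contains all but $M$ generators. Conversely, such a subgroup shows that $\kappa\le M^2$. ∎

**Percolation dimensions.** Georgakopoulos [G] defines three invariants of a finitely generated group: $\mathrm{pdim}$, its exponential version ${}_e\mathrm{pdim}$, and its self-avoiding-walk version $\nu\mathrm{dim}$. They measure the fastest decay of long-range kernels whose critical parameters approach the mean-field value. He conjectures that all three are quasi-isometry invariants.

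He proves that the two growth exponents displayed below are upper bounds for $\mathrm{pdim}$ and ${}_e\mathrm{pdim}$, with equality if the group has a percolative Cayley graph. He also proves $\nu\mathrm{dim}\ge\mathrm{pdim}$, with equality for polynomial growth. Corollary 2 therefore gives the following.

**Corollary 8.** Every finitely generated group that is not virtually cyclic satisfies
$$\mathrm{pdim}=\nu\mathrm{dim}=\limsup_{r\to\infty}\frac{\log|B_r|}{\log r},\qquad{}_e\mathrm{pdim}=\limsup_{r\to\infty}\frac{\log\log|B_r|}{\log r}.$$

Both growth exponents are quasi-isometry invariants, so the conjecture holds for these groups. Moreover, $\mathrm{pdim}=\infty$ for every group of superpolynomial growth, which solves another problem posed in [G].

## References

- [BDL] N. Broutin, L. Devroye, G. Lugosi, *Almost optimal sparsification of random geometric graphs*, arXiv:1403.1274.
- [BS] I. Benjamini, O. Schramm, *Percolation beyond $\mathbb Z^d$, many questions and a few answers*, Electron. Commun. Probab. 1 (1996).
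- [DT] H. Duminil-Copin, V. Tassion, *A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model*, Comm. Math. Phys. 343 (2016).
- [EH] P. Easo, T. Hutchcroft, *The critical percolation probability is local*, arXiv:2310.10983.
- [EST] P. Easo, F. Severo, V. Tassion, *Counting minimal cutsets and $p_c<1$* (2025).
- [G] A. Georgakopoulos, *A notion of dimension based on probability on groups*, arXiv:2404.17278.
- [HST] I. Hartarsky, F. Severo, A. Teixeira, *Weighted isoperimetry implies percolation*, arXiv:2609.07768.
- [K] H. Kesten, *Asymptotics in high dimensions for percolation*, in Disorder in Physical Systems, Oxford University Press (1990).
- [P] M. Penrose, *On the spread-out limit for bond and continuum percolation*, Ann. Appl. Probab. 3 (1993).
- [ST] P. Spanos, M. Tointon, *Spread-out percolation on transitive graphs of polynomial growth*, arXiv:2404.17262.
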